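\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\tS}{{\widetilde S}}
\newcommand{\tH}{{\widetilde H}}
\newcommand{\eps}{\epsilon}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}

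\title{Central limit theorems for geodesic flows on\\ all smooth nonpositively curved surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a central limit theorem for every H\"older observable of the geodesic flow on every closed $C^\infty$ surface of nonpositive curvature and genus at least two. The normalisation lies between $t^{1/2}$ and $(t\log t)^{1/2}$. At the superdiffusive end, we obtain a weak invariance principle whose variance is an explicit sum over flat cylinders. Intermediate normalisations also occur, and we characterise the surfaces on which they do. As part of the proof, we show that every geodesic of zero curvature on such a surface is closed, and that these geodesics fill finitely many cylinders. This answers questions of Katok and Burns for smooth metrics.
\end{abstract}

\tableofcontents

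\section{Introduction}

On a closed surface of negative curvature, H\"older observables of the geodesic flow obey the central limit theorem (CLT) with normalisation $t^{1/2}$~\cite{Ratner}, and also its functional version, the weak invariance principle (WIP)~\cite{DP}.

Much less is known once the curvature may vanish along a whole geodesic. Even the ergodicity of Liouville measure, left open by the work of Pesin~\cite{Pesin}, was settled only recently, by F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu~\cite{RRW}. To our knowledge, limit laws for this measure are available for just two families of examples, both due to Lima, Matheus and Melbourne. In~\cite{LMM24}, the curvature vanishes on one closed geodesic, and the standard CLT and WIP hold. In~\cite{LMM}, it vanishes on a cylinder. An observable then satisfies a CLT and WIP with normalisation $(t\log t)^{1/2}$, unless its two averages over the cylinder are zero, in which case it satisfies the standard CLT. In both families the curvature is negative elsewhere, and near its zero set the surface is a surface of revolution with a power-law profile: $1+(|s|-L)^r$ with $r\ge5$ in~\cite{LMM}. In this paper, we remove these hypotheses.

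\vspace{1ex}
Let $S$ be a closed connected oriented surface of genus at least two, with curvature $K\le0$. (Nonorientable surfaces are handled by passing to the double cover.) Let $g_t$ be the geodesic flow on $M=T^1S$ and $\mu$ the Liouville probability measure. A geodesic is \emph{flat} if $K$ vanishes along it, and $\Deg\subset M$ is the set of vectors tangent to flat geodesics.

The closed geodesics freely homotopic to a prime closed flat geodesic sweep out an immersed Euclidean cylinder $\cC$, of circumference $\ell_\cC$ and width $w_\cC\ge0$. We call $\cC$ a \emph{flat cylinder}, even if $w_\cC=0$, and we count its two orientations separately. Consider the condition
\begin{itemize}
\item[(F)] Every flat geodesic is closed, and there are finitely many flat cylinders.
\end{itemize}
In Theorems~\ref{thm:A}--\ref{thm:C} we assume that \emph{either $S$ is $C^\infty$, or $S$ is $C^4$ and satisfies~(F)}. By Theorem~\ref{thm:D}, the first case is contained in the second.

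Let $v:M\to\mathbb R$ be H\"older and write $v_t=\int_0^tv\circ g_s\,ds$. Let $\bar v_\cC$ be the average of $v$ over the periodic orbits of $\cC$, and set
\[
\sigma_v^2=\frac1{2\pi\area(S)}\sum_\cC \ell_\cC\,w_\cC^2\,\bar v_\cC^{\,2}.
\]
Throughout, $W$ is standard Brownian motion, and limit laws refer to $(M,\mu)$.

\begin{ltheorem}[Nonstandard CLT and WIP]\label{thm:A}
Let $v$ be H\"older with $\int v\,d\mu=0$. Then the processes $t\mapsto(n\log n)^{-1/2}v_{nt}$ converge weakly in $C[0,1]$ to $\sigma_vW$. In particular, $(t\log t)^{-1/2}v_t\to_dN(0,\sigma_v^2)$.
\end{ltheorem}

When $\sigma_v=0$, a smaller normalisation is needed. Fix $\delta>0$ sufficiently small, depending only on $S$. Let $\cU$ be the set of vectors within $\delta$, in position and in angle, of a flat cylinder (see Subsection~\ref{ss:cyl}). An \emph{excursion} is a maximal orbit segment in $\cU$. For $x\in\cU$, let $T(x)$ be the duration of the excursion through $x$, and $X(x)$ the integral of $v$ over it. Define
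\[
H_v(\tau)=\int_{\cU\cap\{T\le\tau\}}\frac{X^2}{T}\,d\mu .
\]

\begin{ltheorem}[CLT for every observable]\label{thm:B}
Let $v$ be H\"older with $\int v\,d\mu=0$.
\begin{itemize}
\item[(a)] If $H_v$ is unbounded, then the processes $t\mapsto(nH_v(\sqrt n))^{-1/2}v_{nt}$ converge weakly in $C[0,1]$ to $W$.
\item[(b)] If $H_v$ is bounded, then $t^{-1/2}v_t\to_dN(0,\sigma^2)$ for some $\sigma^2\ge0$. Moreover $\sigma^2>0$, unless $v$ integrates to zero over every closed geodesic that is not flat.
\end{itemize}
\end{ltheorem}

The growth of $H_v$ is governed by the geometry next to the cylinders. Let $\omega(\eps)$ be the largest width, at most $\delta$, of a collar that adjoins a flat cylinder on one side and has total curvature $\int|K|\le\eps$. (Set $\omega=0$ if there is no cylinder.) Then $\omega(\eps)\to0$ as $\eps\to0$, so
\[
\cN(\tau)=1+\int_{1/\tau}^1\omega(\eps)^2\,\frac{d\eps}\eps=o(\log\tau).
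\]

\begin{ltheorem}[Size of the normalisation]\label{thm:C}
For every H\"older $v$,
\[
H_v(\tau)^{1/2}=(2\sigma_v^2\log\tau)^{1/2}+O(\cN(\tau)^{1/2}).
\]
There is a Lipschitz observable $v$ with $\int v\,d\mu=0$, $\sigma_v=0$ and $1+H_v\approx\cN$.
\end{ltheorem}

Hence the dichotomy between $(t\log t)^{1/2}$ and $t^{1/2}$ found in~\cite{LMM} holds on $S$ if and only if $\int_0^1\omega(\eps)^2\eps^{-1}d\eps<\infty$.

\begin{rmk}
The surfaces of~\cite{LMM} are $C^4$, satisfy (F), and have $\omega(\eps)\approx\eps^{1/(r-1)}$. So we recover the CLT and WIP proved there, now for all $r>4$.

On a real analytic surface, all widths $w_\cC$ vanish and $\omega(\eps)$ is bounded by a power of $\eps$. Every H\"older observable then satisfies the standard CLT and WIP (see Remark~\ref{rmk:WIP}).

A neck of revolution with profile $1+\exp(-(|s|-L)^{-\beta})$ has $\omega(\eps)\approx|\log\eps|^{-1/\beta}$. This yields normalisations of order $(t\log\log t)^{1/2}$ for $\beta=2$ and $t^{1/2}(\log t)^{1/2-1/\beta}$ for $\beta>2$.
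\end{rmk}

Our last main result is geometric.

\begin{ltheorem}[Flat geodesics]\label{thm:D}
If $S$ is $C^\infty$, then $S$ satisfies {\rm(F)}.
\end{ltheorem}

This answers, for smooth metrics, a question of Katok (see~\cite{RRW} and~\cite[Conjecture~1.2]{Wu}) and a question of Burns~\cite[Question~6.2.1]{BM}. Flat strips of positive width were known to be periodic~\cite{RH,CX,CS}, and Wu~\cite{Wu} proved (F) when $\{K<0\}$ has finitely many components. Some smoothness is necessary, since Qiu~\cite{Qiu} has given a $C^{3,1/3}$ counterexample. Our proof uses $24$ derivatives of $K$, and we do not know whether $C^4$ metrics always satisfy~(F).

The proof of Theorem~\ref{thm:D} shares a principle with~\cite{RRW}: an average over flat geodesics vanishes where $K<0$, so it cannot have a small gradient unless it is small. In~\cite{RRW}, following~\cite{Lef}, the gradient is estimated by Fourier analysis in the fibres. We use instead an orthogonality property of crossing tubes, which applies to any invariant measure. Infinite order vanishing of $K$ was also used in~\cite{LL}.

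The limit laws in~\cite{LMM} rest on regularity of the horocycle foliations, in the line of Gerber and Wilkinson~\cite{GW}, and on the Clairaut integral. We replace both by one estimate: the distortion of a pencil of geodesics is bounded by the area that it sweeps out. The probabilistic part uses the martingale method of Gordin~\cite{Gordin}. Earlier nonstandard limit laws in dynamics include~\cite{Gouezel,BG,SV,BCD,LMMb}. We do not address decay of correlations, which is also treated in~\cite{LMM}.

Section~\ref{sec:surf} collects geometric preliminaries, and Section~\ref{sec:flat} proves Theorem~\ref{thm:D}. In Section~\ref{sec:exc}, we study excursions and prove Theorem~\ref{thm:C}. Section~\ref{sec:dist} contains the distortion estimates. These are used in Section~\ref{sec:F} to construct a Gibbs-Markov map on the circle at infinity, for which we prove a WIP in Section~\ref{sec:GM}. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Section~\ref{sec:flow}.

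\paragraph{Notation}
Both $a\ll b$ and $a=O(b)$ mean that $|a|\le Cb$, with $C$ depending only on $S$, $\delta$ and $v$, and $a\approx b$ means $a\ll b\ll a$. The letter $\lambda$ denotes a constant in $(0,1)$, which may increase from one occurrence to the next. We fix a H\"older exponent $\eta\in(0,1)$ for $v$.

\section{Nonpositively curved surfaces}\label{sec:surf}

In this section, $S$ is any $C^4$ surface as in the introduction. Let $\tS$ be its universal cover, $\Gamma$ the deck group, and $\kappa=-K$. By Gauss--Bonnet, $\kappa\not\equiv0$. We use freely the convexity of distance functions on $\tS$, the comparison theorems and the flat strip theorem~\cite{Ballmann}. Since $\kappa\ge0$ is $C^2$, Taylor's formula gives
\begin{equation}\label{eq:kappa}
|\nabla\kappa|\ll\kappa^{1/2},\qquad \kappa(p)\ll\dist(p,\{\kappa=0\})^2 .
\end{equation}

\subsection{Jacobi fields}

Given distinct $p,q\in\tS$, solve $J''=\kappa J$, $J(0)=0$, $J'(0)=1$ along the geodesic from $p$ to $q$. Let $\cJ(p,q)$ and $k(p,q)$ be the values of $J$ and $J'/J$ at $q$. Then $\cJ$ is symmetric, $J$ is convex, $J(t)\ge t$, and $t^{-1}\le J'(t)/J(t)\ll1+t^{-1}$. For points $p,p_1,p_2,q$ in this order on a geodesic, constancy of Wronskians gives
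\begin{align}
\cJ(p,q)&=\cJ(p,p_1)\,\cJ(p_1,q)\,\big(k(p,p_1)+k(q,p_1)\big),\label{eq:W1}\\
\cJ(p,q)\,\cJ(p_1,p_2)&=\cJ(p,p_2)\,\cJ(p_1,q)-\cJ(p,p_1)\,\cJ(p_2,q).\label{eq:W2}
\end{align}

\subsection{Fermi coordinates and flat cylinders}\label{ss:cyl}

In Fermi coordinates $(s,y)$ about an oriented geodesic, $y$ is the signed distance to the geodesic and the metric is $dy^2+G^2ds^2$. Here $G\ge1$, $G_y=\int_0^y\kappa G\,dy$ and $\|\nabla^2y\|=|G_y|/G$. If $\psi$ is the angle between another geodesic and $\partial_s$, then
\begin{equation}\label{eq:Fermi}
\dot y=\sin\psi,\qquad \dot s=G^{-1}\cos\psi,\qquad \dot\psi=G_y\,\dot s .
\end{equation}

The geodesics parallel to a lift of a closed geodesic fill a flat strip. It has finite width because $\kappa\not\equiv0$. For a flat cylinder $\cC$, we use Fermi coordinates about the central line of such a strip. The strip is then $\{|y|\le w_\cC/2\}$, and its stabiliser is generated by $\gamma(s,y)=(s+\ell_\cC,y)$. Put
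\[
\Deg_\cC=\{|y|\le w_\cC/2,\ \psi=0\},\qquad
\cU_\cC=\{|y|<w_\cC/2+\delta,\ |\psi|<\delta\}.
\]
We use the same names for the projections of these sets to $M$.

The two \emph{collars} of width $\delta'$ are $\{0<\pm y-w_\cC/2<\delta'\}/\langle\gamma\rangle$. The total curvature of a collar is the integral of $|G_y|\,ds$ over its outer boundary. It is positive, since the strip is maximal.

Under (F), we take $\delta$ so small that the sets $\cU_\cC$, over all lifts of all cylinders, have disjoint closures, and we put $\cU=\bigcup_\cC\cU_\cC$. This set is invariant under reversal of vectors.

Let $c(t)$, $t\le0$, be a ray at bounded distance from a strip, and let $h(t)$ be its distance to the strip. Then $h$ is convex and nondecreasing. The translates of $c$ by powers of $\gamma$ accumulate on geodesics parallel to the strip, so $h(t)\to0$ as $t\to-\infty$. Thus either $c$ is a parallel line in the strip, or $h>0$ and $\dot h>0$ throughout.

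The next lemma is known. It follows from~\cite{Rug}, and the estimate in the proof is attributed to Petrunin in~\cite{Qiu,RRW}.

\begin{lemma}\label{lem:spiral}
A ray along which $K$ vanishes, and which stays at bounded distance from the strip of a flat cylinder, is a parallel line in that strip.
\end{lemma}

\begin{proof}
Otherwise $h$ and $\dot h$ are positive and tend monotonically to $0$ as $t\to-\infty$. For $t$ very negative, each point of the perpendicular from $c(t)$ to the strip lies between two consecutive translates of $c$, which are $O(\dot h(t))$ apart there. By~\eqref{eq:kappa}, $\kappa\ll\dot h^2$ on this perpendicular. By~\eqref{eq:Fermi}, $\ddot h\ll h\dot h^2$. Hence $(\log\dot h)'\ll h\dot h$ is integrable at $-\infty$, contradicting $\dot h\to0$.
\end{proof}

\begin{cor}\label{cor:open}
Each $\Deg_\cC$ is open in $\Deg$.
\end{cor}

\begin{proof}
Otherwise there are flat geodesics that stay within distance $1$ of the strip for arbitrarily long times before reaching distance $1$. Translate the exit points into a compact set by powers of $\gamma$ and take a limit. This gives a ray contradicting Lemma~\ref{lem:spiral}.
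\end{proof}

\section{Flat geodesics on smooth surfaces}\label{sec:flat}

In this section, $S$ is $C^\infty$. Theorem~\ref{thm:D} reduces to the following statement.

\begin{prop}\label{prop:min}
Every minimal subset of $\Deg$ is a closed orbit.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Corollary~\ref{cor:open}, $\Deg\setminus\bigcup_\cC\Deg_\cC$ is compact. It is invariant and contains no closed orbit, so it is empty by Proposition~\ref{prop:min}. Thus the disjoint open sets $\Deg_\cC$ cover the compact set $\Deg$, and there are finitely many of them.
\end{proof}

Suppose from now on that $E\subset\Deg$ is minimal and is not a closed orbit. Let $\cE$ be the set of oriented geodesics of $\tS$ that project into $E$, and let $y_c$ be the signed distance to $c\in\cE$.

\subsection{Crossing tubes}

Each $c\in\cE$ is recurrent and not closed, so it is a limit of geodesics $c_n\in\cE\setminus\{c\}$. Each $c_n$ meets $c$ at most once. Hence, for all but countably many $s$, zeros of $\kappa$ accumulate at $c(s)$ along the perpendicular to $c$. By Rolle's theorem and continuity, all $y$-derivatives of $\kappa$ vanish on $c$. In particular $\kappa\ll|y_c|^{24}$, uniformly in $c$. Therefore, for all small $\eps>0$,
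\begin{equation}\label{eq:tube}
\kappa<\max\kappa\quad\text{and}\quad\|\nabla^2y_c\|\le\eps^{24}\qquad\text{on }\{|y_c|\le10\eps\}.
\end{equation}
Fix such an $\eps$ and put $\theta=\eps^7$. The implied constants below do not depend on $\eps$.

For $c,c'\in\cE$, let $\alpha\in[0,\pi]$ be the angle between $\nabla y_c$ and $\nabla y_{c'}$. By~\eqref{eq:tube}, $\alpha$ is $2\eps^{24}$-Lipschitz on the intersection of the two $10\eps$-tubes. Let
\[
Q=\{|y_c|<\eps,\ |y_{c'}|<\eps\},
\]
a convex set. Call $(c,c')$ \emph{transverse} if $\sin\alpha\ge\theta$ at some point of $Q$. Choose a smooth $\phi\ge0$ supported in $(-1,1)$ with $\int\phi=1$, and put $\phi_c=\phi(y_c/\eps)$.

\begin{lemma}\label{lem:orth}
If $(c,c')$ is transverse, then $c$ and $c'$ cross, and
$\int_\tS\langle\nabla\phi_c,\nabla\phi_{c'}\rangle\ll\eps^4$.
\end{lemma}

\begin{proof}
Take $p\in Q$ with $\sin\alpha(p)\ge\theta$. In any direction at $p$, one of $y_c,y_{c'}$ has derivative at least $\theta/2$ in absolute value. A segment in $Q$ of length $L$ starting at $p$ therefore satisfies $\theta L/2-\eps^{24}L^2/2\le2\eps$. This fails for $L=8\eps^{-6}$, so $Q\subset B(p,8\eps^{-6})$. Consequently $\alpha$ varies by $O(\eps^{18})$ on $Q$, and $\cot\alpha$ varies by $O(\eps^{18}\theta^{-2})=O(\eps^4)$.

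The map $(y_c,y_{c'}):Q\to(-\eps,\eps)^2$ is a proper local diffeomorphism with connected domain, hence a diffeomorphism. In particular $c$ and $c'$ cross. The Jacobian is $\pm\sin\alpha$, so the integral equals
\[
\iint\eps^{-2}\phi'(y/\eps)\,\phi'(y'/\eps)\cot\alpha\,dy\,dy'.
\]
Since $\int\phi'=0$, only the variation of $\cot\alpha$ contributes.
\end{proof}

\subsection{An early return}

The pigeonhole principle alone gives returns with error $\eps$ in position and $\theta$ in angle after a time of order $(\eps\theta)^{-1}$. Lemma~\ref{lem:orth} gives a much earlier return.

\begin{lemma}\label{lem:return}
There are $c_1,c_2\in\cE$, $\gamma\in\Gamma\setminus\{1\}$ and $\tau=O(\eps^{-4})$ such that $\gamma c_1(t)=c_2(t+\tau)$ for all $t$, $d(c_1(0),c_2(0))\le2\eps$, and the angle $\alpha$ of the pair $(c_1,c_2)$ is at most $5\theta$ at $c_2(0)$.
\end{lemma}

\begin{proof}
Choose an invariant probability measure on $E$. Its lift to $T^1\tS$ is $\Lambda\times dt$, where $\Lambda$ is a $\Gamma$-invariant Radon measure on $\cE$. Let $\cF\subset\tS$ be a bounded fundamental domain. The function
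\[
u=\int_\cE\phi_c\,d\Lambda(c)
\]
is $C^1$ and descends to $S$. Unfolding in Fermi coordinates and using $G\ge1$, we get $\int_Su\ge\eps$. Also $u$ vanishes on a ball in $\{\kappa>0\}$ that does not depend on $\eps$. By the Poincar\'e inequality,
\begin{equation}\label{eq:Poincare}
\eps^2\ll\int_S|\nabla u|^2=\int_\cF\iint\langle\nabla\phi_c,\nabla\phi_{c'}\rangle\,d\Lambda(c)\,d\Lambda(c').
\end{equation}

By $\Gamma$-invariance, the contribution of the transverse pairs is unchanged if we integrate over $\tS$ in place of $\cF$, but keep only the pairs that cross in $\cF$. These pairs have bounded total mass. By Lemma~\ref{lem:orth}, they contribute $O(\eps^4)$.

The other pairs therefore contribute $\gg\eps^2$. Their integrand is $O(\eps^{-2})$, and it vanishes at $p$ unless $p\in Q$ and $\sin\alpha(p)<\theta$. The geodesics passing within distance $1$ of $\cF$ have bounded mass. Hence there are a point $p$ and a unit vector $e$ at $p$ such that
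\[
\cB=\{c'\in\cE:|y_{c'}(p)|<\eps,\ \angle(\nabla y_{c'}(p),e)<2\theta\}
\quad\text{has}\quad\Lambda(\cB)\gg\eps^4 .
\]

Parametrise each $c'\in\cB$ so that $c'(0)$ is its nearest point to $p$. The set $\{\dot c'(t):c'\in\cB,\ 0\le t\le2/\Lambda(\cB)\}$ has measure $2$, so it does not inject into $M$. This provides $c_1,c_2\in\cB$, $\gamma$ and $\tau$. The angle of the pair is at most $4\theta$ at $p$, hence at most $5\theta$ at $c_2(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:min}]
Take $c_1,c_2,\gamma,\tau$ from Lemma~\ref{lem:return} and let $h(t)=y_{c_1}(c_2(t))$. If $h$ were bounded, then $\gamma$ would fix the endpoints of $c_1$, and $c_1$ would project to a closed geodesic. So the convex function $|h|$ is unbounded, say as $t\to+\infty$.

We have $|h(0)|\le2\eps$ and $|\dot h(0)|\le5\theta$. Until $|h|$ reaches $4\eps$, we have $|\ddot h|\le\eps^{24}$ and $\int|\dot h|\le6\eps$, so $\dot h^2\le25\theta^2+12\eps^{25}\le36\theta^2$. Hence there is an interval $I$ of length at least $\eps^{-6}/6$ on which $3\eps\le|h|\le4\eps$ and $|\dot h|\le6\theta$. Say $h>0$ on $I$; the other case is symmetric. By the triangle inequality, the foot of $c_2(t)$ on $c_1$ is $c_1(t+O(\eps))$ for $t\in I$.

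Put $D_0=2\diam S+1$. Choose $z$ with $\kappa(z)=\max\kappa$ and $y_{c_1}(z)>0$, within $D_0$ of the midpoint of $c_1(I)$. Let $(s_j,y_j)$ be the Fermi coordinates of $\gamma^{-j}z$ about $c_1$.

Suppose that $0<y_j\le D_0$ and $[s_j-1,s_j+1]\subset I$. By~\eqref{eq:tube}, $y_j>4\eps$. So the perpendicular from $c_1$ to $\gamma^{-j}z$ crosses $c_2$, towards the positive side of $c_2$, at a height of at least $3\eps$. Since $y_{j+1}=y_{c_2}(\gamma^{-j}z)$, we obtain
\[
0<y_{j+1}\le y_j-3\eps .
\]
Moreover $\gamma^{-j}z$ is within $D_0+1$ of $c_2(s_j)=\gamma c_1(s_j-\tau)$, so $|s_{j+1}-s_j|\ll\eps^{-4}$.

In $D_0/\eps$ steps, $s_j$ moves by $O(\eps^{-5})$, which is less than $|I|/3$ for small $\eps$. The argument therefore applies at each of these steps. Then $y_j$ decreases by more than $D_0$ while staying positive, a contradiction.
\end{proof}

\section{Dynamics of excursions}\label{sec:exc}

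For the rest of the paper, $S$ is $C^4$ and satisfies (F). In this section, we prove Theorem~\ref{thm:C}.

An orbit with an infinite excursion is asymptotic to $\Deg$, and $\mu(\Deg)=0$. By Poincar\'e recurrence, such orbits form a null set. Write $\mu|_\cU=A\times dt$, where $A$ is the \emph{flux measure} on the set of excursions. Then $H_v(\tau)=\int_{T\le\tau}X^2\,dA$. Let $T'\le T$ be the time that an excursion spends outside its strip.

\begin{lemma}\label{lem:neck}
There is a constant $C$ such that $A(T'>t)\ll\omega(C/t)^2\,t^{-2}$ for $t\ge1$. Consequently $\int_{T\le\tau}(T')^2dA\ll\cN(\tau)$.
\end{lemma}

\begin{proof}
Let $h$ be the distance to the strip, and put $\delta'=\omega(C/t)$. If $\delta'<\delta$, then every collar of width $\delta'$ has total curvature at least $C/t$. By convexity, $\{h\ge\delta'\}$ consists of at most two time intervals. On each of them, by~\eqref{eq:Fermi}, $\psi$ is monotone and changes by at least $C/t$ whenever $s$ advances by $\ell_\cC$. Since $|\psi|<\delta$, their total length is at most $t/2$ if $C$ is large.

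If $T'>t$, there is thus an interval of length $t/4$ on which $0<h<\delta'$. On its middle half, convexity gives $|\sin\psi|\le16\delta'/t$. So the excursion spends time at least $t/8$ in a set of $\mu$-measure $O((\delta')^2/t)$. This proves the first statement. The second follows by integration, using $\int T'dA\le1$ for the part $T'\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
An excursion that misses its strip has $X=O(T')$. Up to a null set, the others cross $\{y=0\}$ once, at a point $s\in\mathbb R/\ell_\cC\mathbb Z$ and at an angle $0<|\psi|<\delta$. On these \emph{crossing} excursions,
\[
dA=\frac{|\sin\psi|\,ds\,d\psi}{2\pi\area(S)},\qquad
\frac{w_\cC}{|\sin\psi|}\le T\le\frac{w_\cC+2\delta}{|\sin\psi|},
\]
because the angle is constant in the strip and is no smaller outside it. Inside the strip, $y$ changes by $O(|\psi|)$ per turn. Comparing with a Riemann sum, we get
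\begin{equation}\label{eq:X}
X=\frac{w_\cC\bar v_\cC}{|\sin\psi|}+O(|\psi|^{\eta-1})+O(T').
\end{equation}
On $\{T\le\tau\}$, the squared $L^2(A)$ norm of the first term, summed over $\cC$, is $2\sigma_v^2\log\tau+O(1)$. The second term lies in $L^2(A)$. The first assertion now follows from Lemma~\ref{lem:neck} and the triangle inequality.

For the second, choose $v$ on each $\cU_\cC$ to be a Lipschitz function of $y$, equal to $1$ for $|y|\ge w_\cC/2$ and with zero integral over $|y|\le w_\cC/2$. Extend it to a Lipschitz function on $M$ of mean zero. Then $\sigma_v=0$, and $X=T'+O(|\psi|^{\eta-1})$ on crossing excursions.

Given a small $\psi>0$, take a collar of width $\delta'=\omega(\psi^3)$ and total curvature at most $\psi^3$. A geodesic entering it from the strip at angle $\psi$ crosses it in $O(1/\psi)$ turns, during which its angle grows by $O(\psi^2)$. Hence $T'\ge\delta'/(2\psi)$. For a suitable constant $C$, it follows that
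\[
1+H_v(\tau)\gg1+\int_{C/\tau}^{1/C}\omega(\psi^3)^2\,\frac{d\psi}\psi\gg\cN(\tau).\qedhere
\]
\end{proof}

\section{Distortion of Jacobi fields}\label{sec:dist}

In this section, we obtain the hyperbolicity and regularity estimates needed later. No assumption is made on how $K$ vanishes.

\subsection{Area controls distortion}

Let $(t,\theta)$ be polar coordinates about a point of $\tS$, with area element $J(t,\theta)\,dt\,d\theta$.

\begin{lemma}\label{lem:dist}
$\partial_\theta\log J(L,\theta)\ll\int_0^LJ(t,\theta)\,dt$ for all $L>0$.
\end{lemma}

\begin{proof}
Let $Z''=\kappa Z$ with $Z(L)=0$ and $Z'(L)=-1$. Differentiating the Jacobi equation gives $\partial_\theta J(L)=\int_0^LZJ\,\partial_\theta\kappa\,dt$. By~\eqref{eq:kappa}, $\partial_\theta\kappa\ll\kappa^{1/2}J$.

Put $b=-Z/Z'\ge0$. The Wronskian is $J'Z-JZ'=J(L)$, so $ZJ\le bJ(L)$. Hence
\[
\partial_\theta\log J(L)\ll\int_0^LJ\kappa^{1/2}b\le\int_0^LJ(1+\kappa b^2).
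\]
Now $b'=\kappa b^2-1$ and $b(L)=J(0)=0$. Integrating by parts,
\[
\int_0^LJ\kappa b^2=\int_0^LJ-\int_0^LJ'b\le\int_0^LJ.\qedhere
\]
\end{proof}

\subsection{The swept area is bounded}

Say that a geodesic is \emph{good} at a point if its tangent vector there is not in $\cU$.

\begin{lemma}\label{lem:k}
If $[p,q]$ is good at $q$, then $k(p,q)\gg1$.
\end{lemma}

\begin{proof}
A ray along which $K$ vanishes accumulates only on $\Deg$, so it eventually stays in one $\cU_\cC$. By Lemma~\ref{lem:spiral}, it is tangent to $\Deg$. By compactness, there is $T_0$ such that $\int\kappa\gg1$ along every segment of length $T_0$ that is good at an endpoint.

Let $t=d(p,q)$. If $t\le T_0+1$, use $k\ge1/t$. Otherwise $J'(t)\ge\int_{t-T_0}^t\kappa J\gg J(t-T_0)\gg J(t)$.
\end{proof}

By convexity of $J$, there is therefore $c_0>0$ such that
\begin{equation}\label{eq:growth}
J(t')\ge(1+c_0(t'-t))J(t)\quad\text{for $t'\ge t$, if the geodesic is good at time $t$.}
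\end{equation}

\begin{prop}\label{prop:area}
If $[p,q]$ has length $T$ and is good at $q$, then $\int_0^TJ\ll J(T)$.
\end{prop}

\begin{proof}
Let $c$ be the segment. We will use twice that, for $t_0<t_1$, the function $J-J(t_0)$ is a subsolution of the Jacobi equation. So on $[t_0,t_1]$ it lies below the solution with the same boundary values.

\vspace{1ex}\noindent\emph{One excursion.}
Suppose first that $\dot c(t)\in\cU_\cC$ for $0<t<T$. We may assume that $T$ is large. Write $c$ as a graph $y=y(s)$ over $[s_0,s_1+\ell]$, where $\ell=\ell_\cC$. Then $\gamma^{-1}c$ contains the graph of $y(s+\ell)$ over $[s_0,s_1]$. Let $\cR$ be the region between the two graphs over $[s_0,s_1]$. The function $y(s)$ is bounded and changes direction at most once, so
\[
\area(\cR)\ll\int_{s_0}^{s_1}|y(s+\ell)-y(s)|\,ds\ll1 .
\]

Let $q_1=(s_1,y(s_1))$ and $q_2=(s_1,y(s_1+\ell))$. We claim that $d(q_1,q_2)\approx1$. Indeed, as $T\to\infty$, any limit of such segments modulo $\gamma$, with $q$ as the marked endpoint, is a backward ray at bounded distance from the strip. It is not tangent to $\Deg$, so its distance to the strip is strictly increasing (Subsection~\ref{ss:cyl}). The claim follows by compactness. Since $|\psi|\le\delta$, the distance from $q_2$ to the complete geodesic $c$ is also $\gg1$.

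The two graphs cross at most once. Let $z=c(t_*)$ be the crossing point, or $z=c(0)$ and $t_*=0$ if there is none. The triangle $zq_1q_2$ lies in $\cR$. Let $\beta$ be its angle at $z$, and consider the circular sector with this angle and radius $d(z,q_2)=T-t_*+O(1)$. Outside a ball of bounded radius about $q_1$, this sector lies in the triangle. So it has bounded area, while its arc has length $\gg1$.

By Lemma~\ref{lem:dist}, the Jacobi fields along the radii of the sector are uniformly comparable. Let $J_*$ be the one along $c$, so that $J_*(t_*)=0$ and $J_*'(t_*)=1$. Changing the radius by $O(1)$ costs only a bounded factor, and we get
\begin{equation}\label{eq:beta}
\beta\int_{t_*}^TJ_*\ll1\ll\beta J_*(T).
\end{equation}
If $t_*=0$, we are done.

Otherwise $\beta$ is the crossing angle, and $\cR$ contains the opposite sector, with angle $\beta$ and radius $t_*-O(1)$. Hence $\beta t_*^2\ll1$. By~\eqref{eq:beta}, also $\beta(T-t_*)^2\ll1$, so $\beta T^2\ll1$. Now
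\[
J(T)\ge J'(t_*)J_*(T)\gg\frac{J(t_*)}{\beta t_*}.
\]
We have $J\le J(t_*)$ on $[0,t_*]$ and $J\le J(t_*)+J(T)J_*/J_*(T)$ on $[t_*,T]$. Therefore
\[
\int_0^TJ\ll TJ(t_*)+J(T)\ll(\beta T^2+1)J(T)\ll J(T).
\]

\vspace{1ex}\noindent\emph{General case.}
At good times, $J\ll J'$ by Lemma~\ref{lem:k}. Let $(t_0,t_1)$ be a component of the remaining times. Either $t_0=0$ or $t_0$ is good, so $(t_1-t_0)J(t_0)\ll J(t_1)-J(t_0)$ by~\eqref{eq:growth}. By the subsolution property and the first case, $\int_{t_0}^{t_1}(J-J(t_0))\ll J(t_1)-J(t_0)$. Summing, $\int_0^TJ\ll\int_0^TJ'=J(T)$.
\end{proof}

\begin{cor}\label{cor:J}
The following hold.
\begin{itemize}
\item[(1)] If $d(p,q)\ge1$ and $[p,q]$ is good at $q$, then $|\nabla_q\log\cJ(p,q)|\ll1$.
\item[(2)] If $[p,q]$ is good at both ends, then $\cJ(p,q)\gg d(p,q)^3$.
\item[(3)] Let $\Theta\subset T^1_p\tS$ be an arc, and let $1\le L_0<\dots<L_n$ have gaps at least $1$. Suppose that $g_{L_j}\Theta\cap\cU=\emptyset$ for all $j$, and that the footpoints of $g_{L_n}\Theta$ lie in a ball of radius $O(1)$. Then the corresponding arc of circle has length $O(1)$, and for $x,x'\in\Theta$,
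\[
d(g_{L_j}x,g_{L_j}x')+\int_0^{L_j}d(g_tx,g_tx')\,dt\ll\lambda^{n-j}.
\]
\end{itemize}
\end{cor}

\begin{proof}
(1) The radial derivative is $k(p,q)\ll1$. The normal derivative is $J^{-1}\partial_\theta\log J$, which is bounded by Lemma~\ref{lem:dist} and Proposition~\ref{prop:area}.

(2) Let $p_1$ be the midpoint and $2T=d(p,q)$. By Proposition~\ref{prop:area} and $J(t)\ge t$, both $\cJ(p_1,p)$ and $\cJ(p_1,q)$ are $\gg T^2$. Now use~\eqref{eq:W1} and $k\ge1/T$.

(3) The arc lies on the boundary of a convex subset of the ball, so it is no longer than the boundary of the ball. That is, $\int_\Theta J(L_n,\theta)\,d\theta\ll1$. By~\eqref{eq:growth}, $\int_\Theta J(L_j,\theta)\,d\theta\ll\lambda^{n-j}$. The curve $g_t\Theta$ has speed at most $J+J'$ in the Sasaki metric. Finally, $J'(L_j)\ll J(L_j)$, and $\int_0^{L_j}(J+J')\ll J(L_j)$ by Proposition~\ref{prop:area}.
\end{proof}

\section{The first return map $F:Y\to Y$}\label{sec:F}

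In this section, we construct a Gibbs-Markov map on a subset $Y$ of the circle at infinity $\partial\tS$. Each long excursion will correspond to one iterate.

\subsection{The coding}

The group $\Gamma$ is isomorphic to the Fuchsian group of a regular hyperbolic polygon. By the Morse lemma, $\partial\tS$ is equivariantly homeomorphic to the boundary of the hyperbolic plane. Bowen and Series~\cite{BS} (see also~\cite{AF}) construct finitely many closed arcs $I_i$, which cover the circle and have disjoint interiors, and elements $\gamma_i\in\Gamma$ such that:
\begin{itemize}
\item each $\gamma_i^{-1}I_i$ is a union of arcs $I_j$, and the resulting transition graph is irreducible;
\item the map $f$ given by $\gamma_i^{-1}$ on $I_i$ has a uniformly expanding iterate on the hyperbolic circle.
\end{itemize}
An admissible word $i_0\dots i_n$ determines the arc $\gamma_{i_0}\cdots\gamma_{i_{n-1}}I_{i_n}$, and an admissible sequence determines a point $\xi$. Each point has one or two codings, and only countably many have two. We regard $\xi$ as equipped with a coding.

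Fix $o\in\tS$. Let $c_\xi$ be the ray from $o$ to $\xi$, and put $o_n=\gamma_{i_0}\cdots\gamma_{i_{n-1}}o$. In the hyperbolic plane, $\log|(f^n)'(\xi)|$ is an increment of the Busemann function at $\xi$. So expansion implies that $(o_n)$ is a uniform quasi-geodesic ending at $\xi$. Hence there is $D\ge1+\diam S$ such that every $o_n$ lies within $D$ of $c_\xi$.

We replace $f$ by an iterate of large prime order. This preserves irreducibility and the constant $D$. It ensures that the projections of the $o_n$ to $c_\xi$ occur in order and at least $100D$ apart.

\subsection{Inducing}

Let $\cW$ be the set of all shifts of all codings of endpoints of flat geodesics that meet $\bar B(o,20D)$. Each element of $\cW$ codes an endpoint of a flat geodesic meeting $\bar B(o,21D)$. By (F), $\cW$ is finite. Choose $n_0\ge2$ so large that distinct elements of $\cW$ differ within their first $n_0-1$ letters, and that some admissible word of length $n_0$ begins no element of $\cW$. Call such words \emph{regular}, and their arcs \emph{base arcs}. Let $Y$ be the union of the base arcs.

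Let $R$ be the first return time of $f$ to $Y$, and let $F=f^R$. The word $i_0\dots i_{R+n_0-1}$ that records one return is a \emph{symbol}. An \emph{$n$-cylinder} is the arc determined by $n$ consecutive symbols, and a $0$-cylinder is a base arc. The map $F$ sends each $1$-cylinder onto a base arc by an element of $\Gamma$, and the transitions between base arcs are irreducible.

By the choice of $n_0$, a run of consecutive non-regular words follows a single element of $\cW$. Hence all but countably many points of the circle visit $Y$ infinitely often. For the same reason, the number of symbols with a given value of $R$ is bounded.

For $\xi\in Y$, the \emph{markers} $z_0=o,z_1,z_2,\dots$ are the points $o_n$ at the successive return times. They have the following two properties.
\begin{itemize}
\item[(M1)] $d(z_j,z_{j+1})\approx R(F^j\xi)$. If $R(F^j\xi)\ge2$, then $z_j$ and $z_{j+1}$ lie at bounded distance from the strip of one flat cylinder.
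\item[(M2)] Any vector based within $20D$ of $z_j$ and pointing to $\xi$ is at distance $\gg1$ from $\cU$.
\end{itemize}
Property (M1) holds because the symbol follows an element of $\cW$. For (M2), note that the vectors based in $\bar B(o,20D)$ and pointing to $Y$ form a compact set disjoint from $\Deg$. This set does not depend on $\delta$, so (M2) holds once $\delta$ is small enough.

We apply Corollary~\ref{cor:J}(3) to two kinds of sectors. Its hypotheses follow from (M2).
\begin{itemize}
\item \emph{Forward sectors} consist of the rays from $o$ to an $n$-cylinder, with radii $d(o,z_j)$ for $1\le j\le n$. They have width $O(\lambda^{n-j})$ near $z_j$.
\item \emph{Backward sectors} consist of the geodesics from a distant point $q\in c_\xi$ through a segment $[o,p]\subset\bar B(o,3D)$, with radii $d(q,z_j)$ for $j=n,\dots,0$. At these radii, the geodesics are within $8D$ of $z_j$. Once $q$ is far from $z_n$, their directions towards $q$ are close to the directions towards $\xi$. These sectors have width $O(\lambda^j)$ near $z_j$.
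\end{itemize}

A ray $c$ is \emph{marked} if it meets $\bar B(o,2D)$ and ends in $Y$. It then passes within $3D$ of each marker of its endpoint. Let $t_j$ be the time at which the complete geodesic is nearest to $z_j$. The segment $c[t_j,t_{j+1}]$ is the $j$th \emph{piece} of $c$, and $v^{(j)}(c)$ denotes the integral of $v$ over it. Put $\rho=R^{1-\eta}$.

\begin{lemma}\label{lem:v}
The following hold.
\begin{itemize}
\item[(1)] If $\xi,\xi'$ lie in one $n$-cylinder and $j<n$, then $v^{(j)}(c_\xi)-v^{(j)}(c_{\xi'})\ll\lambda^{n-j}\rho(F^j\xi)$.
\item[(2)] If $c$ is marked and ends at $\xi$, then $v^{(j)}(c)-v^{(j)}(c_\xi)\ll\lambda^j\rho(F^j\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), use the forward sector. For (2), use the backward sector through a point of $c$ in $\bar B(o,2D)$, and let $q\to\xi$. Put $\eps=\lambda^{n-j}$ or $\eps=\lambda^j$ respectively. In either case, the two geodesics can be parametrised so that the distance $d(t)$ between their tangent vectors is $O(\eps)$ at both ends of the $j$th piece, and has integral $O(\eps)$ over it. The times $t_j$ and $t_{j+1}$ for the two geodesics then differ by $O(\eps)$. By H\"older's inequality, $\int d(t)^\eta dt\ll\eps^\eta R(F^j\xi)^{1-\eta}$.
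\end{proof}

\subsection{The Gibbs-Markov property}

Let $\nu_p$ be the image on $\partial\tS$ of angular measure at $p\in\tS$.

\begin{prop}\label{prop:nu}
Let $I$ be a base arc, and suppose that all rays from $p$ to $I$ are marked. Then $\nu_p$ and $\nu_o$ are equivalent on $I$. Moreover $\log(d\nu_p/d\nu_o)$ oscillates by $O(\lambda^n)$ on each $n$-cylinder in $I$, uniformly in $p$ and $n\ge0$.
\end{prop}

\begin{proof}
For $\xi\in I$ and large $L$, put $q=c_\xi(L)$ and $h_L(\xi)=\cJ(o,q)/\cJ(p,q)$. As $\xi$ moves, the direction of $[p,q]$ at $p$ turns at the rate $h_L\cos\angle_q(o,p)$ relative to $\nu_o$. This angle tends to $0$ uniformly as $L\to\infty$. Hence, for every arc $I'\subset I$,
\[
\nu_p(I')=\lim_{L\to\infty}\int_{I'}h_L\,d\nu_o .
\]
It suffices to show that $\log h_L$ oscillates by $O(\lambda^n)$ on a given $n$-cylinder for all large $L$. For then the ratios $\nu_p(I')/\nu_o(I')$, over subarcs of that cylinder, agree up to a factor $\exp O(\lambda^n)$. Note that $[p,q]$ meets $\bar B(o,3D)$ for large $L$.

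We begin with a bound $O(1)$ on all of $I$. Let $p_0\in[p,q]$ be at distance $d(p,o)+1$ from $p$, so $d(p_0,o)\le7D$. By (M2), Lemma~\ref{lem:k} and~\eqref{eq:W1}, $\cJ(p,q)\approx\cJ(p,p_0)\cJ(p_0,q)$. By Corollary~\ref{cor:J}(1) along $[o,p_0]$, $\cJ(p_0,q)\approx\cJ(o,q)$. So $h_L\approx\cJ(p,p_0)^{-1}$. As $\xi$ varies, $p_0$ describes an arc of bounded length on a circle about $p$. By Corollary~\ref{cor:J}(1) again, $\log\cJ(p,p_0)$ has bounded oscillation.

We may now assume that $j=\lfloor n/3\rfloor$ is large. Let $p_1,p_2\in[o,q]$ be at distances $d(o,z_j)$ and $d(o,z_{2j})$ from $o$. Let $p_1',p_2'\in[p,q]$ be at the same distances from $q$ as $p_1,p_2$. By the backward sector, $d(p_i,p_i')\ll\lambda^j$. By the forward sector, $p_1$ and $p_2$ move by $O(\lambda^j)$ as $\xi$ ranges over the cylinder.

By~\eqref{eq:growth}, $\cJ(o,p_1)\ll\lambda^j\cJ(o,p_2)$. Also $\cJ(p_2,q)\le\cJ(p_1,q)$. So~\eqref{eq:W2} gives
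\[
\cJ(o,q)=(1+O(\lambda^j))\,\frac{\cJ(o,p_2)\,\cJ(p_1,q)}{\cJ(p_1,p_2)} .
\]
The same holds along $[p,q]$. Therefore
\[
\log h_L=\log\frac{\cJ(o,p_2)}{\cJ(p,p_2')}+\log\frac{\cJ(p_1,q)}{\cJ(p_1',q)}+\log\frac{\cJ(p_1',p_2')}{\cJ(p_1,p_2)}+O(\lambda^j).
\]
By (M2), the segments occurring here are good at $p_i$ or $p_i'$, and they remain so when these points move by $O(\lambda^j)$. By Corollary~\ref{cor:J}(1), the second and third terms are $O(\lambda^j)$, and the first is constant on the cylinder up to $O(\lambda^j)$.
\end{proof}

If $F=\gamma^{-1}$ on a $1$-cylinder, then $\nu_o(\gamma B)=\nu_{\gamma^{-1}o}(B)$, and all rays from $\gamma^{-1}o$ to the image arc are marked. So Proposition~\ref{prop:nu} says that $(F,\nu_o)$ is an irreducible Gibbs-Markov map with finitely many images.

We use the following standard consequences~\cite[Section~1]{AD}. There is an ergodic $F$-invariant probability measure $\mu_Y$, with $d\mu_Y/d\nu_o\approx1$ on $Y$. Let $P$ be its transfer operator, and let $\mathrm{Lip}$ be the space of Lipschitz functions for the metric $\lambda^{s}$, where $s$ is the number of common initial symbols. Then:
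\begin{itemize}
\item[(G1)] $\|P^ng\|_{\mathrm{Lip}}\ll\|g\|_1$ whenever $g$ is constant on $n$-cylinders.
\item[(G2)] $P$ is quasicompact on $\mathrm{Lip}$, so $I-P$ is invertible on its mean zero subspace.
\end{itemize}

\begin{lemma}\label{lem:R}
$\mu_Y(R=n)\ll n^{-3}$. In particular, $\rho\in L^2$.
\end{lemma}

\begin{proof}
The rays from $o$ to a $1$-cylinder with $R=n$ are good at $o$ and at radius $d(o,z_1)\approx n$. At that radius they span an arc of bounded length. By Corollary~\ref{cor:J}(2), their angular measure is $O(n^{-3})$. The number of such cylinders is bounded.
\end{proof}

\section{Limit laws for the first return map}\label{sec:GM}

In this section, we turn the integrals of $v$ along rays into Birkhoff sums for $F$ and prove a WIP for these sums. Let $E_n$ be conditional expectation with respect to $n$-cylinders. Write $V_n=\sum_{j<n}V\circ F^j$, and put
\[
\Phi_n(\xi)=\sum_{j<n}v^{(j)}(c_\xi),\qquad \Psi=\sum_{j\ge0}\lambda^j\rho\circ F^j\in L^2 .
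\]

\begin{lemma}\label{lem:V}
There is $V\in L^1(\mu_Y)$, with mean $\bar V$, having the following properties.
\begin{itemize}
\item[(1)] $V_n-\Phi_n\ll\Psi\circ F^n$.
\item[(2)] The function $U=E_1V$ satisfies $U(\xi)-v^{(0)}(c)\ll\rho(\xi)$ for each marked ray $c$ ending at $\xi$. In particular $U\ll R$, and $V-U\in L^2$.
\item[(3)] $V=\bar V+m+\chi\circ F-\chi$, where $Pm=0$ and $\chi\ll\Psi$.
\end{itemize}
\end{lemma}

\begin{proof}
A translate of $c_\xi$ is a marked ray ending at $F^n\xi$, and its $j$th piece is the translate of the $(n+j)$th piece of $c_\xi$. By Lemma~\ref{lem:v}(2),
\begin{equation}\label{eq:shift}
v^{(n+j)}(c_\xi)-v^{(j)}(c_{F^n\xi})\ll\lambda^j\rho(F^{n+j}\xi).
\end{equation}
Hence $V=\lim_k(\Phi_k-\Phi_{k-1}\circ F)$ exists almost everywhere. Telescoping gives $V_n=\lim_k(\Phi_k-\Phi_{k-n}\circ F^n)$, so (1) follows from~\eqref{eq:shift}.

By (G1), $E_n(\rho\circ F^i)\ll1$ for $i\ge n$. Together with (1) and Lemma~\ref{lem:v}, this gives (2).

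Put $g_1=U-\bar V$, and $g_n=E_nV-E_{n-1}V$ for $n\ge2$. With $k=\lfloor n/2\rfloor$,
\[
V=\Phi_k-\Phi_{k-1}\circ F+O\Big(\sum_{i\ge k}\lambda^i\rho\circ F^i\Big).
\]
Lemma~\ref{lem:v}(1) bounds the oscillation of the first two terms on $(n-1)$-cylinders. We obtain $g_n\ll\lambda^n\sum_{i<n}\rho\circ F^i$ for $n\ge2$. By (G1) and (G2), we can define
\[
\chi_n=\sum_{j=1}^{n-1}P^jg_n+(I-P)^{-1}P^ng_n,\qquad\text{so that}\quad(I-P)\chi_n=Pg_n .
\]
Now $P^j(\rho\circ F^i)$ equals $\rho\circ F^{i-j}$ for $j\le i$, and is bounded for $j>i$. Hence $\chi_n\ll n^2\lambda^n\sum_{i<n}\rho\circ F^i$ for all $n\ge1$. So $\chi=\sum_n\chi_n\ll\Psi$ after increasing $\lambda$, and $(I-P)\chi=P(V-\bar V)$. This proves (3).
\end{proof}

Define $\tH(\tau)=\int_{R\le\tau}U^2d\mu_Y$. If $\tH$ is unbounded, put $a_n^2=n\tH(\sqrt n)$ and $\tilde\sigma^2=1$. If $\tH$ is bounded, then $m\in L^2$, and we put $a_n^2=n$ and $\tilde\sigma^2=\int m^2d\mu_Y$.

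\begin{prop}\label{prop:WIP}
Suppose that $\bar V=0$. Under any probability measure absolutely continuous with respect to $\mu_Y$, the processes $t\mapsto a_n^{-1}V_{\lfloor nt\rfloor}$ converge weakly to $\tilde\sigma W$ on every bounded time interval.
\end{prop}

\begin{proof}
We first work under $\mu_Y$. Since $\chi\in L^2$, we have $\max_{j\le n}|\chi\circ F^j|=o(\sqrt n)$ almost surely, so we may replace $V$ by $m$. As $Pm=0$, the functions $m\circ F^j$, read in reverse order, are martingale differences.

A sequence of martingales starting at $0$ converges to $\tilde\sigma W$ if the expected largest jump tends to $0$ and the quadratic variation at each time $t$ tends to $\tilde\sigma^2t$ in probability~\cite[Theorem~7.1.4]{EK}. The increments of $W$ are invariant in law under time reversal. By stationarity, it therefore suffices to show that
\begin{equation}\label{eq:mart}
\int\max_{j<n}|m\circ F^j|\,d\mu_Y=o(a_n),\qquad
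a_n^{-2}\sum_{j<nt}m^2\circ F^j\to\tilde\sigma^2t\ \text{ in probability.}
\end{equation}
If $\tH$ is bounded, this follows from $m\in L^2$ and the ergodic theorem.

Suppose that $\tH$ is unbounded, so that $n=o(a_n^2)$. Since $m-U\in L^2$ and $U\ll R$, Lemma~\ref{lem:R} gives $\mu_Y(|m|>x)\ll x^{-2}$. So the first expression in~\eqref{eq:mart} is $O(\sqrt n)$. In the second, we may replace $m$ by $U$, by the triangle inequality in $\ell^2$ and the ergodic theorem for $(m-U)^2$.

Fix $t$ and $B\ge2$, and put $g=U^21_{\{R\le B\sqrt n\}}$. Outside a set of measure $O(tB^{-2})$, we have $U^2\circ F^j=g\circ F^j$ for all $j<nt$. By Lemma~\ref{lem:R},
\[
\int g\,d\mu_Y=\tH(\sqrt n)+O(\log B),\qquad\|g\|_2\ll B\sqrt n .
\]
The function $g$ is constant on $1$-cylinders. By (G1) and (G2), $g-\int g$ is the sum of a function in $\ker P$ and the coboundary of another function, both of $L^2$ norm $O(\|g\|_2)$. So $\sum_{j<nt}g\circ F^j$ has standard deviation $O(Bn\sqrt t)=o(a_n^2)$. Letting $n\to\infty$ and then $B\to\infty$ proves~\eqref{eq:mart}.

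Finally, $a_n^{-1}\max_{j\le nt}|V\circ F^j|\to0$ in probability, so the processes are asymptotically $F$-invariant. For an ergodic map, the convergence in law of such a sequence passes to every absolutely continuous probability measure~\cite[Theorem~1]{Zw}.
\end{proof}

\section{Limit laws for the flow}\label{sec:flow}

In this section, we prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Reduction to the first return map}

Lift $x\in M$ to a vector based in $\bar B(o,D)$. Its ray passes within $2D$ of each point $o_n$ in the coding of its endpoint. For almost every $x$, this coding has a first regular subword, at position $n$ say. Translating by the deck transformation that sends $o_n$ to $o$, we obtain a marked ray $c_x$. Let $\zeta=\zeta(x)\in Y$ be its endpoint.

For a fixed base point and a fixed initial word, Proposition~\ref{prop:nu} applies. Hence the law of $\zeta$ under $\mu$ is absolutely continuous with respect to $\mu_Y$.

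Let $t_n=t_n(x)$ be the marker times of $c_x$. By (M1), $t_{n+1}-t_n\approx R(F^n\zeta)$. By Lemmas~\ref{lem:v}(2) and~\ref{lem:V}(1),
\begin{equation}\label{eq:red}
v_{t_n}(x)=V_n(\zeta)+O(\Psi(F^n\zeta))+O_x(1),
\end{equation}
where $O_x(1)$ is bounded in $n$ for almost every $x$. Applying this to $v\equiv1$ shows that $t_n/n$ converges almost surely to a constant $\bar\varphi\in(0,\infty)$. For general $v$, it follows that $v_t/t\to\bar V/\bar\varphi$ almost surely. By bounded convergence, $\bar V=\bar\varphi\int v\,d\mu$.

\begin{lemma}\label{lem:H}
There is $C$ such that each piece of a marked ray, with segments of length $C$ removed from both ends, lies in one excursion. Moreover $H_v=\tH/\bar\varphi+O(1)$.
\end{lemma}

\begin{proof}
By (M1) and convexity, a long piece stays at bounded distance from one strip. A complete geodesic at bounded distance from the strip is tangent to $\Deg$. The first statement follows by compactness.

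By (M2), no excursion contains a marker time. So the excursions in a long piece consist of one main excursion and others of bounded total duration. The main one has $T\approx R$ and, by Lemma~\ref{lem:V}(2), $X=U+O(\rho)$, where $R,U,\rho$ are evaluated at $F^j\zeta$ for the $j$th piece. Hence, for every piece, the sum of $X^21_{\{T\le\tau\}}$ over its excursions equals
\[
U^21_{\{R\le\tau\}}+O\big(R^{2-\eta}+R^21_{\{\tau/C'\le R\le C'\tau\}}\big)
\]
for a constant $C'$. By Lemma~\ref{lem:R}, the error has mean $O(1)$, uniformly in $\tau$.

By the ergodic theorem for $F$, the time average of $X^2T^{-1}1_{\{T\le\tau\}}$ along almost every orbit is $\tH(\tau)/\bar\varphi+O(1)$. Integrating with respect to $\mu$ gives the result.
\end{proof}

\subsection{Proof of the CLT and WIP}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $\bar V=0$. Define $n(t)$ by $t_{n(t)}\le t<t_{n(t)+1}$, with $n(t)=0$ for $t<t_0$. Then $n(t)/t\to1/\bar\varphi$ almost surely. By Proposition~\ref{prop:WIP} and a random change of time~\cite[Section~14]{Bill},
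\begin{equation}\label{eq:change}
\big(t\mapsto a_N^{-1}V_{n(Nt)}(\zeta)\big)\to_w\tilde\sigma\bar\varphi^{-1/2}W\qquad\text{as }N\to\infty .
\end{equation}
Here $N$ may be taken real. By~\eqref{eq:red},
\begin{equation}\label{eq:err}
\sup_{t\le N}|v_t-V_{n(t)}(\zeta)|\ll\max_{j\le n(N)}(R+\Psi)(F^j\zeta)+O_x(1).
\end{equation}
By Lemma~\ref{lem:R}, the right-hand side is $O(\sqrt N)$ in probability.

(a) By Lemma~\ref{lem:H}, $\tH$ is unbounded and $a_N^2/\bar\varphi\sim NH_v(\sqrt N)$. Since $\sqrt N=o(a_N)$, the result follows from~\eqref{eq:change} and~\eqref{eq:err}.

(b) Now $\tH$ is bounded and $V\in L^2$. By Lemma~\ref{lem:H}, the distance from $t$ to the nearest marker time is $O(1+T(g_tx))$ for $t\ge t_0$, where $T=0$ off $\cU$. The law of $T\circ g_t$ does not depend on $t$. Also $\max_{j\le n}(|V|+\Psi)\circ F^j=o(\sqrt n)$ almost surely. So~\eqref{eq:red} shows that $t^{-1/2}(v_t-V_{n(t)}(\zeta))\to0$ in probability. By~\eqref{eq:change}, the CLT holds with $\sigma^2=\bar\varphi^{-1}\int m^2d\mu_Y$.

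Suppose that $\sigma^2=0$. Then $m=0$, and Lemma~\ref{lem:V} gives
\begin{equation}\label{eq:cob}
\Phi_n\ll\Psi+\Psi\circ F^n\qquad\text{almost everywhere.}
\end{equation}
Let $c$ be a lift of a closed geodesic that is not flat. The points $o_n$ in a coding of $c(+\infty)$ stay at bounded distance from $c$. So the shifts of this coding take finitely many values, and it is eventually periodic. Its periodic part is not in $\cW$, since $c$ is not asymptotic to a flat geodesic.

After translating $c$, we may thus assume that $\xi=c(+\infty)$ lies in $Y$ and has a periodic sequence of symbols, of period $k$ say. The deck transformation $\gamma$ of one period has axis $c$. This axis is the limit of the rays $\gamma^{-j}c_\xi$, so it contains a marked ray. Let $b$ be the integral of $v$ along $c$ over one period of $\gamma$.

In the $jk$-cylinder of $\xi$, choose $\xi'$ satisfying~\eqref{eq:cob} with $\Psi(F^{jk}\xi')$ bounded independently of $j$. Then $\Psi(\xi')$ is also bounded independently of $j$, and hence so is $\Phi_{jk}(\xi')$. By Lemma~\ref{lem:v}, $\Phi_{jk}(\xi')-jb$ is bounded as well. Thus $b=0$.
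\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:C}, $H_v(\sqrt n)/\log n\to\sigma_v^2$. If $H_v$ is unbounded, the result follows from Theorem~\ref{thm:B}(a). If $H_v$ is bounded, then $\sigma_v=0$, and $\sup_{t\le n}|v_t|=O(\sqrt n)$ in probability by~\eqref{eq:change} and~\eqref{eq:err}.
\end{proof}

\begin{rmk}\label{rmk:WIP}
Suppose that all widths $w_\cC$ vanish and that $\cN$ is bounded. Theorem~\ref{thm:C} and Lemma~\ref{lem:H}, applied to $v\equiv1$, give $R\in L^2$. Then the right-hand side of~\eqref{eq:err} is $o(\sqrt N)$ almost surely. Hence every H\"older observable of mean zero satisfies the standard WIP.
\end{rmk}

\end{document}
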